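# Mixed Maximin Identification: The Optimal Sample Complexity of Matrix Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many payoffs of an $n\times n$ zero-sum game must be queried to compute $\epsilon$-optimal mixed strategies. The classical answer, due to Grigoriadis and Khachiyan (1995), is $O(n\epsilon^{-2}\log n)$. We show that the logarithm can be reduced but not removed: the right order is $n\epsilon^{-2}\log(\epsilon^{-1}\log n)$, that is, $n\log\log n$ at any small fixed accuracy. For noisy payoffs, we determine the complexity up to absolute constants jointly in the size, the accuracy and the risk. For exact payoffs, the bounds match when $\epsilon\ge n^{-1/2+\omega}$, for any fixed $\omega>0$. The lower bound technique also shows that the minimax expected regret of an $n$-armed bandit facing an adaptive adversary is of order $\sqrt{nT\log n}$, and not $\sqrt{nT}$.

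**Keywords:** multi-armed bandit problems, zero-sum games, query complexity, adaptive adversaries

## 1. Setting: A Bandit Model for Games with Simultaneous Moves

A program that plays a game often has no table of payoffs, only a simulator that evaluates one pair of moves at a time. Garivier, Kaufmann and Koolen (2016) modelled this as a bandit problem in which player B replies after seeing the move of player A. A single action is then optimal for A. When the players move simultaneously, they must randomize, and the object to identify is a mixed strategy. This is the problem considered here.

Player A picks a row $i$, player B picks a column $j$, and A receives $\mu_{i,j}$, where $\mu\in[0,1]^{n\times m}$ is unknown. The value of the game is $v=\max_x\min_y x^\top\mu y$, where $x$ and $y$ range over mixed strategies. A query to the pair $(i,j)$ returns a number in $[0,1]$ whose conditional mean given the past is $\mu_{i,j}$. Two cases are of particular interest:

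- in the *rollout model*, the answer is a fresh Bernoulli sample;
- in the *exact model*, the answer is $\mu_{i,j}$ itself.

A randomized algorithm selects its queries sequentially, stops after $\tau$ of them, and recommends a pair $(\hat x,\hat y)$. It is *$(\epsilon,\delta)$-PAC* if, for every $\mu$,

$$
\mathbb P_\mu\Big(\min_j(\hat x^\top\mu)_j\ge v-\epsilon\ \text{ and }\ \max_i(\mu\hat y)_i\le v+\epsilon\Big)\ge1-\delta .
$$

We write $\mathcal T_{\rm roll}(n,\epsilon,\delta)$ and $\mathcal T_{\rm ex}(n,\epsilon,\delta)$ for the infimum of $\sup_\mu\mathbb E_\mu[\tau]$ over such algorithms for $n\times n$ games, in the two models.

**Related work.** Grigoriadis and Khachiyan (1995) showed that $O(n\epsilon^{-2}\log n)$ exact queries suffice, while deterministic algorithms need $\Omega(n^2)$. Their method underlies much of sublinear optimization (Clarkson et al., 2012), and the same bound appears in the study of payoff queries (Fearnley and Savani, 2016). In the rollout model, one obtains it by letting two adversarial bandit algorithms play each other (Auer et al., 2002; Neu, 2015). The lower bounds that we know of have order $n\epsilon^{-2}$, as for best-arm identification (Mannor and Tsitsiklis, 2004), where this order is attained (Even-Dar et al., 2006). To our knowledge, the logarithmic gap for games has remained open, even for fixed $\epsilon$.

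Other lines of work leave this gap untouched. Variance reduction helps at very high accuracy, but reads the whole matrix (Carmon et al., 2019). Instance-dependent guarantees are studied by Maiti et al. (2023) and by Jiang and Zhang (2026). Deeper turn-based games are treated by Kaufmann and Koolen (2017), and strict pure equilibria by Dallant (2026).

A similar gap exists for regret. Audibert and Bubeck (2010) obtained the optimal expected regret $O(\sqrt{nT})$ against oblivious adversaries, but their bound against adaptive adversaries keeps a factor $\sqrt{\log n}$. We know of no earlier proof that this factor is needed.

**Contributions.** We close both gaps. Our upper bound shares a principle with the M-LUCB algorithm of Garivier et al. (2016): at any moment, a maximin certificate is obstructed only by a time-dependent shortlist of arms, and the argument can be carried out on that shortlist. Their confidence level nevertheless comes from a union bound over all arms. We make the confidence level, too, depend on the shortlist only.

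Section 2 shows that the shortlist has size polynomial in $\epsilon^{-1}\log n$, which gives the upper bound. Section 3 builds games in which the recommended strategy must answer every member of a hidden shortlist of comparable size. This gives the lower bounds, including the one on regret. Section 4 discusses what remains. The proofs are in the Appendix.

**Notation.** We write $[n]=\{1,\dots,n\}$ and $\Sigma_n$ for the probability simplex on $[n]$. Logarithms are natural, $n,m\ge2$, and

$$
\kappa(n,\epsilon)=\min\{n,\ \epsilon^{-1}\log n\}.
$$

## 2. A Self-Play Algorithm: M-Floor

We first describe the game from the side of one player, who has a loss matrix $M\in[0,1]^{n\times m}$. Let $(\mathcal F_t)$ be the filtration of the interaction. At round $t$, the opponent picks any $\mathcal F_{t-1}$-measurable $y_t\in\Sigma_m$, and we put $\ell_t=My_t$. The player draws $I_t\sim p_t$ and observes $Y_t\in[0,1]$ with $\mathbb E[Y_t\mid\mathcal F_{t-1},I_t]=\ell_{t,I_t}$. The regret with respect to arm $i$ on the interval $(a,b]$ is

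$$
R_i(a,b)=\sum_{a<t\le b}\big(\langle p_t,\ell_t\rangle-\ell_{t,i}\big).
$$

The algorithm combines three known tools: the polynomial potentials of Audibert and Bubeck (2010), the implicit exploration estimator of Kocák et al. (2014) and Neu (2015), and a floor on the probabilities, as used for tracking by Herbster and Warmuth (2001). The floor lets an arm recover quickly after it has been misjudged.

**M-Floor algorithm**

*Parameters.* $\epsilon\in(0,e^{-2}]$ and $\theta\in(0,1/2]$. Set $\gamma=\epsilon/n$ and $\eta=\epsilon n^{\theta-1}$. Let $B$ be the Bregman divergence of $\Phi(p)=-\frac1{\theta(1-\theta)}\sum_ip_i^{1-\theta}$, and let $\Sigma_n^\gamma=\{p\in\Sigma_n:\min_ip_i\ge\gamma\}$.

*Initialization.* $p_1$ is uniform.

*Main loop.* At round $t$:

- draw $I_t\sim p_t$, observe $Y_t$, and set $\hat\ell_{t,i}=Y_t\mathbf 1(I_t=i)/(p_{t,i}+\gamma)$;
- let $p_{t+1}$ minimize $\eta\langle p,\hat\ell_t\rangle+B(p,p_t)$ over $\Sigma_n^\gamma$.

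To solve a game, we run one copy for each player. The two copies draw $I_t$ and $J_t$ independently, and one query to $(I_t,J_t)$ returns $X_t$. Player A is given the loss $1-X_t$, and player B the loss $X_t$. After $T$ rounds, we recommend the time averages of the two sampling distributions.

### 2.1 Analysis of the Algorithm

**Theorem 1.** *Let $r=\lceil\epsilon^{-2}\log(2n)\rceil$ and $D=\lceil r\log m+\log(n+1)\rceil+1$. Let $\delta\in(0,1)$, and assume one of the following:*

*(i) $\theta=1/\log(1/\epsilon)$ and $T\ge n\epsilon^{-2}\log\frac{2D}{\epsilon\delta}$;*

*(ii) $\theta=1/2$ and $T\ge n\epsilon^{-2}\log\frac{n+3}{\delta}$.*

*Then, whatever the opponent does, M-Floor satisfies $\max_iR_i(0,T)\le24\epsilon T$ with probability at least $1-\delta$.*

Case (ii) is the known rate, which we include to cover very small $\epsilon$. Case (i) is the new one.

**Corollary 2.** *For $\epsilon\in(0,1]$ and $\delta\le1/3$, there is an $(\epsilon,\delta)$-PAC algorithm for $n\times m$ games, in both models, whose number of queries is deterministic and at most*

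$$
C\,\frac{n+m}{\epsilon^2}\,\log\frac{\kappa(n+m,\epsilon)}{\delta},
$$

*where $C$ is an absolute constant.*

**Sketch of Proof.** Call an arm a *contender* at time $t$ if $R_i(0,t)>12\epsilon T$. These are the arms that currently threaten the certificate. The set of contenders is a device of the analysis, and the algorithm does not compute it.

An arm becomes a contender only if its losses have been overestimated. This happens to many arms, but it is exponentially unlikely to happen to all the arms of a given large set. On the other hand, the contenders form a sublevel set of $M\bar y_t$, where $\bar y_t$ is the opponent's average strategy. Up to a small margin there are at most $e^D$ such sets. Hence there are at most $D$ contenders at any time. Counting arguments of this type go back to Haussler and Welzl (1987) and Clarkson (1995).

This alone does not conclude, as a single bad arm ruins the guarantee. However, the contenders at time $t$ are determined by the past, and the floor gives a regret bound on $(t,T]$ that involves only future estimation errors. To keep them from gaining much more, it is therefore enough to take a union bound over $D$ arms and $1/\epsilon$ checkpoints.

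## 3. Lower Bounds

### 3.1 Rollouts and Exact Payoffs

**Theorem 3.** *There is an absolute constant $c>0$ such that, for all $n\ge2$, $\epsilon\le1/640$ and $\delta\le1/3$,*

$$
\mathcal T_{\rm roll}(n,\epsilon,\delta)\ \ge\ c\,\frac n{\epsilon^2}\log\frac{\kappa(n,\epsilon)}\delta .
$$

**Theorem 4.** *For every $\omega\in(0,1/2)$, there are $c_\omega>0$ and $n_\omega$ such that, for $n\ge n_\omega$ and $n^{-1/2+\omega}\le\epsilon\le1/640$,*

$$
\mathcal T_{\rm ex}(n,\epsilon,1/3)\ \ge\ c_\omega\,\frac n{\epsilon^2}\log\frac{\log n}\epsilon .
$$

Both bounds match Corollary 2 up to the constant. Their proofs use only one of the two recommended strategies at a time. By the symmetry $\mu\mapsto1-\mu^\top$, they therefore also hold for algorithms that recommend only $\hat x$, or only $\hat y$.

**Sketch of Proof.** At most $k$ hidden rows carry a bonus of order $\epsilon$. Player B can neutralize any $k$ rows, but cannot neutralize most rows at once. With $n$ columns, this can be arranged for $k\approx\log n$, and also for $k\approx1/\epsilon$ as long as this is a small power of $n$. A near-optimal $\hat y$ must neutralize *every* row that carries a bonus. Missing none of them costs order $\epsilon^{-2}\log k$ samples on a typical row. Related $\log k$ factors appear in noisy selection (Feige et al., 1994), top-$k$ identification (Kalyanakrishnan et al., 2012) and collaborative learning (Blum et al., 2017).

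In the exact model, the noise has to be written into the matrix, where B could exploit it. We add rows that force B to spread its weight over many more entries than it can read in a typical row.

### 3.2 Adaptive Adversaries

Consider an $n$-armed bandit in which an adversary chooses the rewards $g_t\in[0,1]^n$ as a function of $I_1,\dots,I_{t-1}$, and the learner observes only $g_{t,I_t}$. The regret is

$$
\mathrm{Reg}_T=\max_i\sum_{t\le T}g_{t,i}-\sum_{t\le T}g_{t,I_t}.
$$

Such an adversary is not limited to $n$ columns, so $k$ can be taken proportional to $n$.

**Theorem 5.** *There are absolute constants $c>0$ and $n_0$ such that, for $n\ge n_0$ and $T\ge n\log n$, every algorithm has $\mathbb E[\mathrm{Reg}_T]\ge c\sqrt{nT\log n}$ against some adaptive adversary.*

The Exp3.P algorithm has expected regret $O(\sqrt{nT\log n})$ against every adaptive adversary (Auer et al., 2002; Bubeck and Cesa-Bianchi, 2012, Chapter 3). Theorem 5 shows that this is minimax optimal. It is compatible with the $O(\sqrt{nT})$ bounds on the pseudo-regret, in which the maximum over arms is taken outside the expectation.

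## 4. Discussion and Perspectives

The table summarizes the results at constant risk, in the parameter ranges of the theorems.

| Problem | Earlier lower bound | Earlier upper bound | Optimal order |
|---|---|---|---|
| Games, rollouts | $n\epsilon^{-2}$ | $n\epsilon^{-2}\log n$ | $n\epsilon^{-2}\log\kappa(n,\epsilon)$ |
| Games, exact payoffs | $n\epsilon^{-2}$ | $n\epsilon^{-2}\log n$ | $n\epsilon^{-2}\log(\epsilon^{-1}\log n)$ |
| Regret, adaptive adversary | $\sqrt{nT}$ | $\sqrt{nT\log n}$ | $\sqrt{nT\log n}$ |

The classical bound for games is thus optimal when $\epsilon$ is polynomially small in $n$. It is suboptimal by an unbounded factor when $\epsilon=n^{-o(1)}$.

Three limitations should be noted. We count queries: each round of M-Floor solves a convex problem, and we do not claim to improve the running time of Grigoriadis and Khachiyan. Our bounds need not match when $n$ and $m$ are very unequal, nor in the exact model when $\epsilon$ is close to or below $n^{-1/2}$. Finally, the constants and the thresholds on $n$ have not been optimized, and they are far too large for practical use.

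## References

- I. Althöfer. On sparse approximations to randomized strategies and convex combinations. *Linear Algebra Appl.*, 1994.
- J.-Y. Audibert and S. Bubeck. Regret bounds and minimax policies under partial monitoring. *JMLR*, 2010.
- P. Auer, N. Cesa-Bianchi, Y. Freund and R. Schapire. The nonstochastic multiarmed bandit problem. *SIAM J. Comput.*, 2002.
- A. Blum, N. Haghtalab, A. Procaccia and M. Qiao. Collaborative PAC learning. *NIPS*, 2017.
- S. Bubeck and N. Cesa-Bianchi. Regret analysis of stochastic and nonstochastic multi-armed bandit problems. *Found. Trends Mach. Learn.*, 2012.
- Y. Carmon, Y. Jin, A. Sidford and K. Tian. Variance reduction for matrix games. *NeurIPS*, 2019.
- K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.
- K. Clarkson, E. Hazan and D. Woodruff. Sublinear optimization for machine learning. *J. ACM*, 2012.
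- J. Dallant. An optimal deterministic algorithm for finding a strict saddlepoint. arXiv:2607.22312, 2026.
- E. Even-Dar, S. Mannor and Y. Mansour. Action elimination and stopping conditions for the multi-armed bandit and reinforcement learning problems. *JMLR*, 2006.
- J. Fearnley and R. Savani. Finding approximate Nash equilibria of bimatrix games via payoff queries. *ACM Trans. Econ. Comput.*, 2016.
- U. Feige, P. Raghavan, D. Peleg and E. Upfal. Computing with noisy information. *SIAM J. Comput.*, 1994.
- A. Garivier, E. Kaufmann and W. M. Koolen. Maximin action identification: a new bandit framework for games. *COLT*, 2016.
- M. Grigoriadis and L. Khachiyan. A sublinear-time randomized approximation algorithm for matrix games. *Oper. Res. Lett.*, 1995.
- D. Haussler and E. Welzl. Epsilon-nets and simplex range queries. *Discrete Comput. Geom.*, 1987.
- M. Herbster and M. Warmuth. Tracking the best linear predictor. *JMLR*, 2001.
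- J. Jiang and M. Zhang. An LP-based approach for bilinear saddle point problem with instance-dependent guarantee and noisy feedback. arXiv:2602.12513, 2026.
- S. Kalyanakrishnan, A. Tewari, P. Auer and P. Stone. PAC subset selection in stochastic multi-armed bandits. *ICML*, 2012.
- B. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. *Izv. Akad. Nauk SSSR*, 1977.
- E. Kaufmann, O. Cappé and A. Garivier. On the complexity of best-arm identification in multi-armed bandit models. *JMLR*, 2016.
- E. Kaufmann and W. M. Koolen. Monte-Carlo tree search by best arm identification. *NIPS*, 2017.
- T. Kocák, G. Neu, M. Valko and R. Munos. Efficient learning by implicit exploration in bandit problems with side observations. *NIPS*, 2014.
- R. Lipton and N. Young. Simple strategies for large zero-sum games with applications to complexity theory. *STOC*, 1994.
- A. Maiti, K. Jamieson and L. Ratliff. Instance-dependent sample complexity bounds for zero-sum matrix games. *AISTATS*, 2023.
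- S. Mannor and J. Tsitsiklis. The sample complexity of exploration in the multi-armed bandit problem. *JMLR*, 2004.
- G. Neu. Explore no more: improved high-probability regret bounds for non-stochastic bandits. *NIPS*, 2015.

## Appendix A. Analysis of the M-Floor Algorithm

Put $\Lambda=\epsilon^2T/n=\gamma\epsilon T$. In both cases of Theorem 1 we have $\Lambda\ge1$, and in case (i) we also have $\Lambda\ge\log(1/\epsilon)$. Define the estimation errors

$$
E_i(a,b)=\sum_{a<t\le b}(\hat\ell_{t,i}-\ell_{t,i}).
$$

We use three lemmas, proved after the theorem. Lemma 7 is due to Neu (2015). Lemma 8 is the sparsification argument of Althöfer (1994) and Lipton and Young (1994).

**Lemma 6.** *There is an event $\mathcal G$ of probability at least $1-3e^{-\Lambda}$ on which*

$$
R_i(a,b)\le9\epsilon T+E_i(a,b)
$$

*for all $i$. This holds for all $0\le a\le b\le T$ in case (i), and for $a=0$ and all $b\le T$ in case (ii).*

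**Lemma 7.** *For every fixed $S\subseteq[n]$ and $a\ge0$, the process $\exp\big(\gamma\sum_{i\in S}E_i(a,t)\big)$, $t\ge a$, is a supermartingale started at $1$.*

**Lemma 8.** *There is a family $\mathcal S$ of at most $(n+1)m^r$ subsets of $[n]$, depending only on $M$ and $\epsilon$, with the following property. For all $y\in\Sigma_m$ and $c\in\mathbb R$, some $S\in\mathcal S$ satisfies*

$$
\{i:(My)_i<c-2\epsilon\}\subseteq S\subseteq\{i:(My)_i<c\}.
$$

### A.1 Proof of Theorem 1

By Lemma 7 and Markov's inequality, for all $i$ and $a$,

$$
\mathbb P\big(E_i(a,T)>\epsilon T\mid\mathcal F_a\big)\le e^{-\Lambda}.\tag{1}
$$

In case (ii), Lemma 6 and a union bound give $\max_iR_i(0,T)\le10\epsilon T$, except with probability $(n+3)e^{-\Lambda}\le\delta$. We now treat case (i). Let

$$
V_t=\{i:R_i(0,t)>12\epsilon T\}.
$$

This set is $\mathcal F_t$-measurable, and $V_0=\emptyset$.

*Step 1: there are few contenders.* Let $\mathcal G'$ be the event that

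$$
\gamma\sum_{i\in S}E_i(0,t)\le\log|\mathcal S|+\Lambda\qquad\text{for all }S\in\mathcal S\text{ and }t\le T .
$$

By Lemma 7, Ville's inequality and a union bound, $\mathbb P(\mathcal G')\ge1-e^{-\Lambda}$.

Fix $1\le t\le T$ and let $\bar y_t=t^{-1}\sum_{s\le t}y_s$. Then

$$
R_i(0,t)=\sum_{s\le t}\langle p_s,\ell_s\rangle-t\,(M\bar y_t)_i .
$$

Apply Lemma 8 with $y=\bar y_t$ and $c=t^{-1}\big(\sum_{s\le t}\langle p_s,\ell_s\rangle-10\epsilon T\big)$. Since $t\le T$, it provides $S\in\mathcal S$ with

$$
V_t\subseteq S\subseteq\{i:R_i(0,t)>10\epsilon T\}.
$$

On $\mathcal G$, every $i\in S$ has $E_i(0,t)>\epsilon T$. On $\mathcal G\cap\mathcal G'$, it follows that $|S|\Lambda\le\log|\mathcal S|+\Lambda$. As $\Lambda\ge1$,

$$
|V_t|\le\log|\mathcal S|+1\le D\qquad\text{for all }t\le T.\tag{2}
$$

*Step 2: contenders are estimated correctly afterwards.* Let $h=\lceil\epsilon T\rceil$, so that $h\le2\epsilon T$. Call the multiples of $h$ in $[1,T]$ *checkpoints*. There are at most $1/\epsilon$ of them. For each checkpoint $t$, since $V_t$ is $\mathcal F_t$-measurable, (1) gives

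$$
\mathbb P\big(|V_t|\le D\ \text{ and }\ \exists i\in V_t:E_i(t,T)>\epsilon T\big)\le De^{-\Lambda}.
$$

Let $\mathcal G''$ be the event that this happens at no checkpoint. Then $\mathbb P(\mathcal G'')\ge1-(D/\epsilon)e^{-\Lambda}$.

*Step 3: conclusion.* Work on $\mathcal G\cap\mathcal G'\cap\mathcal G''$ and fix an arm $i$. Its regret grows by at most $1$ per round. If $i$ is a contender at no checkpoint, then $R_i(0,T)\le12\epsilon T+h\le14\epsilon T$.

Otherwise, let $t$ be the first checkpoint with $i\in V_t$. For the same reason, $R_i(0,t)\le14\epsilon T$. By (2) and the definition of $\mathcal G''$, we have $E_i(t,T)\le\epsilon T$. Lemma 6 then gives $R_i(t,T)\le10\epsilon T$. Hence $R_i(0,T)\le24\epsilon T$.

The total failure probability is at most $(4+D/\epsilon)e^{-\Lambda}\le(2D/\epsilon)e^{-\Lambda}\le\delta$. ∎

### A.2 Proof of Corollary 2

Run both copies with accuracy $\epsilon/48$ and risk $\delta/2$. Player A has the loss matrix $1-\mu$, and player B has $\mu^\top$. Adding their two regret bounds gives, with probability at least $1-\delta$,

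$$
\max_i(\mu\hat y)_i-\min_j(\hat x^\top\mu)_j\le\epsilon .
$$

The value $v$ lies between these two terms, so the algorithm is PAC. For both players, $D=O(\epsilon^{-2}\log^2(n+m))$. Taking the better of cases (i) and (ii) gives the stated number of queries. ∎

### A.3 Proof of Lemma 6

For $u\in\Sigma_n^\gamma$, the optimality condition defining $p_{t+1}$ gives

$$
\eta\langle p_{t+1}-u,\hat\ell_t\rangle\le B(u,p_t)-B(u,p_{t+1})-B(p_{t+1},p_t).
$$

We bound $\eta\langle p_t-p_{t+1},\hat\ell_t\rangle-B(p_{t+1},p_t)$ coordinate by coordinate. A coordinate with $p_{t+1,j}\ge p_{t,j}$ contributes a nonpositive amount, because $\hat\ell_t\ge0$. For any other coordinate, the second derivative $x^{-1-\theta}$ of the potential is at least $p_{t,j}^{-1-\theta}$ on $[p_{t+1,j},p_{t,j}]$. Its contribution is therefore at most $\frac12\eta^2p_{t,j}^{1+\theta}\hat\ell_{t,j}^{\,2}$. Summing over $t$,

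$$
\sum_{a<t\le b}\langle p_t-u,\hat\ell_t\rangle\le\frac{B(u,p_{a+1})}\eta+\sum_{a<t\le b}A_t,
\qquad A_t=\frac\eta2\sum_jp_{t,j}^{1+\theta}\hat\ell_{t,j}^{\,2}.\tag{3}
$$

Dropping the negative term $\Phi(u)$ from the divergence,

$$
B(u,p)\le\frac{\sum_jp_j^{1-\theta}}{1-\theta}+\frac{\sum_ju_jp_j^{-\theta}}\theta\le\frac{n^\theta+(\min_jp_j)^{-\theta}}\theta .
$$

In case (i), $\gamma^{-\theta}=en^\theta$, so $B(u,p)/\eta\le4n\log(1/\epsilon)/\epsilon\le4\epsilon T$ for every $p\in\Sigma_n^\gamma$. In case (ii), $B(u,p_1)/\eta\le4n/\epsilon\le4\epsilon T$.

Take $u=(1-\epsilon)e_i+\gamma\mathbf 1$, and put $Z_t=\gamma\sum_j\hat\ell_{t,j}$. Then $\langle p_t,\hat\ell_t\rangle=Y_t-Z_t$ and $\langle u,\hat\ell_t\rangle\le\hat\ell_{t,i}+Z_t$. So (3) implies

$$
\sum_{a<t\le b}(Y_t-\hat\ell_{t,i})\le4\epsilon T+\sum_{t\le T}(2Z_t+A_t).\tag{4}
$$

Only one coordinate of $\hat\ell_t$ is nonzero, and $p_{t,j}\ge\gamma$. Hence $0\le Z_t\le1/2$ and $0\le A_t\le\eta\gamma^{\theta-1}/2=\epsilon^\theta/2\le1/2$. Moreover,

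$$
\mathbb E[Z_t\mid\mathcal F_{t-1}]\le n\gamma=\epsilon,\qquad
\mathbb E[A_t\mid\mathcal F_{t-1}]\le\frac\eta2\sum_jp_{t,j}^\theta\le\frac\eta2n^{1-\theta}=\frac\epsilon2 .
$$

By the Azuma–Hoeffding inequality, the last sum in (4) is at most $3.5\epsilon T$, except with probability $e^{-8n\Lambda/9}\le e^{-\Lambda}$. By its maximal version,

$$
\max_{b\le T}\Big|\sum_{t\le b}\big(\langle p_t,\ell_t\rangle-Y_t\big)\Big|\le\frac{\epsilon T}2,
$$

except with probability $2e^{-n\Lambda/2}\le2e^{-\Lambda}$. On the intersection $\mathcal G$ of these two events, $R_i(a,b)\le\epsilon T+7.5\epsilon T+E_i(a,b)$. ∎

### A.4 Proofs of Lemmas 7 and 8

For Lemma 7, let $z=\gamma Y_t/p_{t,I_t}$. Since $Y_t\le1$, we have $\gamma\hat\ell_{t,I_t}\le z/(1+z)\le\log(1+z)$. Therefore

$$
\mathbb E\Big[e^{\gamma\sum_{i\in S}\hat\ell_{t,i}}\,\Big|\,\mathcal F_{t-1}\Big]
\le1+\mathbb E\big[z\mathbf 1(I_t\in S)\mid\mathcal F_{t-1}\big]
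=1+\gamma\sum_{i\in S}\ell_{t,i}\le e^{\gamma\sum_{i\in S}\ell_{t,i}} .
$$

For Lemma 8, let $\mathcal S$ consist of the strict sublevel sets of the vectors $My'$, where $y'$ is the empirical distribution of a sequence of $r$ columns. There are at most $m^r$ such vectors, each with at most $n+1$ sublevel sets. Given $y$, draw the $r$ columns independently from $y$. By Hoeffding's inequality, $\|My'-My\|_\infty>\epsilon$ has probability at most $2ne^{-2r\epsilon^2}<1$. Fix a $y'$ for which this does not happen, and take $S=\{i:(My')_i<c-\epsilon\}$. ∎

## Appendix B. Proofs of the Lower Bounds

All three theorems rest on one experiment. Let $k\ge e^{3200}$ and $N\ge8k$ be integers, and let $0<\Delta\le1/4$. Put

$$
\rho=\frac k{20N},\qquad a=\frac{\log k}{3200}\ge1,\qquad K=\frac a{\Delta^2}.
$$

There are $N$ coins, with independent types $\sigma_i\in\{-1,0,1\}$ such that $\mathbb P(\sigma_i=1)=\mathbb P(\sigma_i=-1)=\rho/2$. Coin $i$ shows $1$ with probability $1/2+\sigma_i\Delta$, and $0$ otherwise. A coin is *biased* if $\sigma_i\ne0$. By Markov's inequality,

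$$
\mathbb P(\text{more than }k\text{ coins are biased})\le0.05.\tag{5}
$$

**Lemma 9.** *Consider an adaptive procedure that makes at most $NK/100$ flips in expectation, and then outputs $h\in[0,\infty)^N$ with $\sum_ih_i\le N/8$. Let $\mathcal F$ be generated by its transcript and its internal randomness. The types are independent given $\mathcal F$. Moreover, there is an $\mathcal F$-measurable set $U$ with $\mathbb P(|U|\ge N/4)\ge0.88$, such that every $i\in U$ has been flipped at most $K$ times and satisfies*

$$
h_i\le\frac14,\qquad\mathbb P(\sigma_i=s\mid\mathcal F)\ge\frac{\sqrt k}{40N}\quad\text{for }s=\pm1 .
$$

*In particular, $U$ contains a coin of type $+1$ with probability at least $0.87$.*

**Proof.** Let $\nu_i$ be the number of flips of coin $i$, and $e_i$ its number of ones minus its number of zeros. The likelihood of a transcript factorizes over the coins, which gives the conditional independence. The likelihood ratio of type $\pm1$ against type $0$ is

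$$
\lambda_i^\pm=(1-4\Delta^2)^{\nu_i/2}\Big(\frac{1+2\Delta}{1-2\Delta}\Big)^{\pm e_i/2}.
$$

Call $i$ *unsettled* if $\nu_i\le K$ and $|e_i|\le10\sqrt K$, and *settled* otherwise. Since $\Delta\le1/4$, an unsettled coin satisfies

$$
|\log\lambda_i^\pm|\le\tfrac83K\Delta^2+40\sqrt K\Delta=\tfrac83a+40\sqrt a\le43a .
$$

Each nonzero type then has posterior probability at least $(\rho/2)e^{-86a}\ge\rho/(2\sqrt k)=\sqrt k/(40N)$.

For a fair coin, Kolmogorov's inequality shows that the excess of ones over zeros leaves $[-10\sqrt K,10\sqrt K]$ within the first $K$ flips with probability at most $1/100$. The expected number of settled coins is thus at most

$$
\frac{\sum_i\mathbb E[\nu_i]}K+N\rho+\frac N{100}\le0.03N .
$$

With probability at least $0.88$, there are at most $N/4$ settled coins. At most $N/2$ coins have $h_i>1/4$. We let $U$ be the set of unsettled coins with $h_i\le1/4$. Finally, when $|U|\ge N/4$, the conditional probability that $U$ has no coin of type $+1$ is at most $e^{-\sqrt k/160}<0.01$. ∎

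### B.1 The Columns of Player B

Fix $\omega\in(0,1/2)$, let $n$ be large in terms of $\omega$, and let $\epsilon\le1/640$. Set $\Delta=32\epsilon$ and

$$
k_1=\Big\lfloor\frac\omega4\log n\Big\rfloor,\qquad
k_2=\Big\lfloor\min\Big\{\frac{n^\omega}8,\frac1{2\Delta}\Big\}\Big\rfloor,\qquad k=\max\{k_1,k_2\}.
$$

For large $n$, we have $k\ge e^{3200}$, $8k\le n^\omega$ and $\log\log n\le2\log k$. If the minimum in $k_2$ is attained by its first term, then $\log k\ge(\omega/2)\log n$. Otherwise $\log(1/\epsilon)\le2\log k$. In both cases,

$$
\log k\ge\frac\omega2\log\kappa(n,\epsilon).\tag{6}
$$

Let $N$ be the largest multiple of $8k$ not exceeding $n/4$, so that $N\ge n/8$. Split the coins into $8k$ groups of equal size. Define a matrix $H$ with $N$ rows and $m_0$ columns as follows.

- If $k=k_1$, there is one column for each set of $k$ groups, equal to the indicator of their union. Then $m_0=\binom{8k}k\le(8e)^k\le n^\omega$.
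- Otherwise, there is one column for each group, equal to $k$ times its indicator. Then $m_0=8k\le n^\omega$.

In both cases $0\le\Delta H_{i,j}\le1/2$, and the following properties hold.

**(H1)** For every set of at most $k$ coins, there is $z\in\Sigma_{m_0}$ with $(Hz)_i\ge1$ on that set. Indeed, choose $k$ groups that cover the set. Take the corresponding column in the first case, and the uniform mixture of the $k$ corresponding columns in the second.

**(H2)** For every $z\in\Sigma_{m_0}$, $\sum_i(Hz)_i=N/8$.

The games below have at most $n$ rows and $n$ columns. We make them $n\times n$ by duplicating rows and columns. This preserves the value, and merging the duplicates preserves the guarantee of a strategy.

### B.2 Proof of Theorem 3

*The term $\log(1/\delta)$.* Let $\mathbb P_0$ correspond to the constant matrix $1/2$. Let $\mathbb P_i$ correspond to the same matrix with row $i$ raised to $1/2+3\epsilon$. A PAC algorithm has $\mathbb P_i(\hat x_i\ge2/3)\ge1-\delta$. The events $\{\hat x_i\ge2/3\}$ are disjoint, so all but at most one of them have $\mathbb P_0$-probability at most $1/2$.

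Write $\mathrm{kl}$ for the binary relative entropy and $\tau_i$ for the number of queries to row $i$. The change-of-measure inequality (Kaufmann et al., 2016, Lemma 1) states that, for every event $\mathcal E$ determined at the stopping time,

$$
\mathbb E_0[\tau_i]\,\mathrm{kl}(\tfrac12,\tfrac12+3\epsilon)\ge\mathrm{kl}\big(\mathbb P_0(\mathcal E),\mathbb P_i(\mathcal E)\big).
$$

We have $\mathrm{kl}(\frac12,\frac12+3\epsilon)\le36\epsilon^2$, and $\mathrm{kl}(\frac12,1-\delta)\ge\frac1{20}\log(1/\delta)$ for $\delta\le1/3$. Summing over rows,

$$
\mathbb E_0[\tau]\ge\frac{(n-1)\log(1/\delta)}{720\,\epsilon^2}.\tag{7}
$$

Since $\kappa\le n$, this proves the theorem for $n$ below any absolute constant.

*The term $\log\kappa$.* Use Section B.1 with $\omega=1/4$. The game has a row $(i,s)$ for each coin $i$ and sign $s=\pm1$, and

$$
\mu_{(i,s),j}=\frac12+\frac\Delta2\,(s\sigma_i-H_{i,j}).
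$$

A rollout can be simulated with one flip $\xi$ of coin $i$. It suffices to draw a Bernoulli variable with parameter

$$
\frac12+\frac s2\Big(\xi-\frac12\Big)-\frac\Delta2H_{i,j}\in[0,1].
$$

Suppose that a PAC algorithm has $\mathbb E_\mu[\tau]\le NK/100$ on every game. By (H2), Lemma 9 applies with $h=H\hat y$. Together with (5), it shows that with probability at least $0.82$, at most $k$ coins are biased and some $i\in U$ has $\sigma_i=1$. On this event, (H1) gives $v\le1/2$, whereas

$$
(\mu\hat y)_{(i,1)}\ge\frac12+\frac{3\Delta}8>v+\epsilon .
$$

This contradicts $\delta\le1/3$. Hence $\mathcal T_{\rm roll}\ge NK/100$, which is at least $c\,n\epsilon^{-2}\log\kappa$ by (6). Combining this with (7) concludes. ∎

### B.3 Proof of Theorem 4

We need two standard facts. The first is a weak form of a theorem of Kashin (1977).

**Lemma 10.** *For every $d\ge1$, there are $d'=O(d\log(2d))$ vectors $w^1,\dots,w^{d'}\in\{\pm1\}^d$ such that $\frac1{d'}\sum_u|\langle w^u,z\rangle|\ge\|z\|_2/40$ for all $z\in\mathbb R^d$.*

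**Proof.** For a unit vector $z$ and a uniform sign vector $w$, we have $\mathbb E\langle w,z\rangle^4\le3$. The Paley–Zygmund inequality gives $\mathbb P(|\langle w,z\rangle|\ge1/2)\ge3/16$. Take a $1/(4\sqrt d)$-net of the sphere with at most $(1+8\sqrt d)^d$ points, and draw $d'=\lceil70d\log(1+8\sqrt d)\rceil$ independent sign vectors.

For a given net point $z$, fewer than $d'/10$ of them satisfy $|\langle w^u,z\rangle|\ge1/2$ with probability at most $e^{-d'/66}$, by Hoeffding's inequality. By a union bound, some draw avoids this at every net point. Moving to an arbitrary unit vector changes each inner product by at most $1/4$. ∎

**Lemma 11.** *A weighted sum of independent Bernoulli variables with parameters in $[1/4,3/4]$ is at least its mean with probability at least $1/12$.*

**Proof.** Let $X$ be the centered sum, and assume $X\not\equiv0$. Each summand has kurtosis at most $3$, so $\mathbb EX^4\le3(\mathbb EX^2)^2$. Hölder's inequality gives $(\mathbb E|X|)^2\ge\mathbb EX^2/3$. Also $\frac12\mathbb E|X|=\mathbb EX_+\le\sqrt{\mathbb EX^2\,\mathbb P(X>0)}$. ∎

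*The game.* Use the parameters of Section B.1. Let $d=\lfloor(640\epsilon)^{-2}\rfloor$ and $b=\lfloor\omega\log_2n\rfloor$. Then $d\ge1/(800\Delta^2)$ and $b\ge\omega\log n\ge\log k$, so

$$
K\le bd/4.\tag{8}
$$

Let $L$ be the smallest multiple of $bd$ that is at least $256\Delta^{-2}\log n$. Partition $[L]$ into $bd$ classes of equal size. Flip each coin $L$ times in advance, with outcomes $\xi_{i,l}$. The columns are the pairs $(j,l)\in[m_0]\times[L]$, and there are two kinds of rows.

- For each coin $i$ and sign $s$, a row with entries $\frac12+\frac s2(\xi_{i,l}-\frac12)-\frac\Delta2H_{i,j}$.
- For each $u\in[d']$ and $\zeta\in\{\pm1\}^b$, a row with entries $\frac12+\frac14(f_{\mathrm{class}(l)}-\bar f)$. Here $f=(\zeta_1w^u,\dots,\zeta_bw^u)\in\{\pm1\}^{bd}$, and $\bar f$ is the average of its coordinates.

All entries lie in $[0,1]$. Since $\epsilon^{-2}\le n^{1-2\omega}$, both $m_0L$ and $2^bd'$ are $O(n^{1-\omega}\log n)$. For large $n$, the game therefore has at most $n$ rows and $n$ columns.

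A query reveals at most one new $\xi_{i,l}$, which is a fresh flip of coin $i$. An algorithm is thus a procedure in the sense of Lemma 9. Let $z\in\Sigma_{m_0}$ and $q\in\Sigma_L$ be the marginals of $\hat y$, and let $\bar q\in\Sigma_{bd}$ be the distribution that $q$ induces on the classes. Suppose that the algorithm makes at most $NK/100$ queries in expectation on every game. We apply the lemma with $h=Hz$.

*The value is small.* Let $\mathcal E$ be the event that at most $k$ coins are biased, and that every coin has $|L^{-1}\sum_l\xi_{i,l}-\frac12-\sigma_i\Delta|\le\Delta/16$. By (5) and Hoeffding's inequality, $\mathbb P(\mathcal E)\ge0.95-2N/n^2\ge0.94$.

On $\mathcal E$, player B can use the strategy of (H1) for the biased coins, together with a uniform $l$. Rows of the second kind then pay $1/2$, and rows of the first kind pay at most $1/2+\Delta/32=1/2+\epsilon$. So, on $\mathcal E$, a correct recommendation holds every row to at most $1/2+2\epsilon$.

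*A correct recommendation is spread out.* Let $g=\bar q-\mathbf 1/(bd)$, and split it into $b$ blocks $g_1,\dots,g_b\in\mathbb R^d$. A row of the second kind pays $\frac12+\frac14\langle f,g\rangle$ against $\hat y$. Maximizing over $\zeta$ and averaging over $u$, Lemma 10 gives

$$
\max_f\langle f,g\rangle\ge\frac1{40}\sum_{c=1}^b\|g_c\|_2\ge\frac{\|g\|_1}{40\sqrt d}.
$$

On $\mathcal E$, a correct recommendation therefore has $\|g\|_1\le320\epsilon\sqrt d\le1/2$. A set $Q\subseteq[L]$ with $|Q|\le K$ meets at most a quarter of the classes, by (8). Hence

$$
q(Q)\le\frac14+\frac{\|g\|_1}2\le\frac12.\tag{9}
$$

*Some row is missed.* For $i\in U$, let $Q_i$ be the set of indices $l$ for which $\xi_{i,l}$ has been revealed, so that $|Q_i|\le K$. Choose $s_i=\pm1$, measurably with respect to $\mathcal F$, such that $s_i\sum_{l\in Q_i}q_l(\xi_{i,l}-\frac12)\ge0$. Define

$$
\mathcal B_i=\Big\{\sigma_i=s_i\ \text{ and }\ s_i\sum_{l\notin Q_i}q_l\big(\xi_{i,l}-\tfrac12\big)\ge\Delta\,\big(1-q(Q_i)\big)\Big\}.
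$$

Given $\mathcal F$ and the types, the unrevealed flips are independent with their original laws. The events $\mathcal B_i$ are thus independent given $\mathcal F$. By Lemmas 9 and 11, each has conditional probability at least $\sqrt k/(480N)$. So at least one of them occurs with probability at least $0.88-e^{-\sqrt k/1920}\ge0.87$.

Suppose that $\mathcal E$ and some $\mathcal B_i$ both occur, and that the recommendation is correct. By (9) and $h_i\le1/4$, row $(i,s_i)$ pays at least

$$
\frac12+\frac12\cdot\frac\Delta2-\frac\Delta2\cdot\frac14=\frac12+4\epsilon,
$$

which is a contradiction. The algorithm therefore errs with probability at least $0.81$, and is not $(\epsilon,1/3)$-PAC. Hence $\mathcal T_{\rm ex}\ge NK/100$. In the range of the theorem, $\kappa=\epsilon^{-1}\log n$, and (6) concludes. ∎

### B.4 Proof of Theorem 5

Take one coin per arm, so that $N=n$, and let $k=\lfloor n/8\rfloor$. Choose

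$$
\Delta=\sqrt{\frac{n\log k}{320000\,T}} .
$$

Then $\Delta\le1/4$ and $T=NK/100$.

Describe the algorithm by the conditional laws $p_t$ of $I_t$ given its earlier actions and rewards. At round $t$, the adversary lets $H_t\in\{0,1\}^n$ be the indicator of the $k$ arms with largest $p_{t,i}$, breaking ties by index. With fresh flips $\xi_{t,i}$ of all the coins, it sets

$$
g_{t,i}=\frac12+\frac12\Big(\xi_{t,i}-\frac12\Big)-\frac\Delta2H_{t,i}\in[0,1].
$$

Given the types and the past, this reward has mean $\bar g_{t,i}=\frac12+\frac\Delta2(\sigma_i-H_{t,i})$.

*The learner earns little.* If at most $k$ coins are biased, then $\langle p_t,\sigma\rangle\le\langle p_t,H_t\rangle$, so $\langle p_t,\bar g_t\rangle\le1/2$. In any case, $\langle p_t,\bar g_t\rangle\le1/2+\Delta/2$. By (5),

$$
\mathbb E\sum_tg_{t,I_t}\le\frac T2+0.025\,\Delta T .
$$

*Some arm earns more.* The vector $H_t$ is determined by the learner's history, and each round reveals one flip. Lemma 9 therefore applies with $h=T^{-1}\sum_tH_t$. With probability at least $0.87$, some arm has $\sigma_i=1$ and $h_i\le1/4$, so that $\sum_t\bar g_{t,i}\ge T(\frac12+\frac{3\Delta}8)$. Every arm always has $\sum_t\bar g_{t,i}\ge T(\frac12-\Delta)$. Thus

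$$
\mathbb E\max_i\sum_t\bar g_{t,i}\ge\frac T2+0.195\,\Delta T .
$$

Given the types, each $\sum_t(\bar g_{t,i}-g_{t,i})$ is a sum of $T$ independent centered variables with range $1/2$. The expected maximum of these $n$ sums is at most $\sqrt{T\log n/8}$. Altogether, for $n$ large,

$$
\mathbb E[\mathrm{Reg}_T]\ge0.17\,\Delta T-\sqrt{\frac{T\log n}8}\ \ge\ \frac{\Delta T}{10}\ \ge\ c\sqrt{nT\log n}.
$$

By averaging, we can fix the types and the table of flips so that this inequality still holds. The rewards at round $t$ are then a deterministic function of $I_1,\dots,I_{t-1}$. ∎
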